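# Arithmeticity without unipotents: Nori's problem and the monodromy of cyclic covers of the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a discrete subgroup of a simple orthogonal or unitary group of higher real rank which contains a lattice of a hyperplane stabilizer either preserves the hyperplane or is itself a lattice. This answers a problem of Nori for these pairs, for uniform as well as non-uniform lattices. The resulting arithmeticity criterion needs no unipotent elements. We use it to determine when the monodromy of $y^d=\prod(x-z_j)^{k_j}$ is discrete in every signature of higher rank. We also show that the Burau representation at roots of unity has cocompact arithmetic image of higher rank in infinitely many cases.

## 1. Introduction

Fix $d\ge3$ and integers $0<k_j<d$ with $\gcd(d,k_1,\dots,k_n)=1$. Let $\Gamma$ be the monodromy group of the family
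$$y^d=(x-z_1)^{k_1}\cdots(x-z_n)^{k_n}$$
on a primitive eigenspace of $H^1$. It is the image of a Gassner representation. It preserves a Hermitian form over $\mathbb Q(e^{2\pi i/d})$ and an integral lattice. Following Griffiths and Schmid, one asks when $\Gamma$ is *arithmetic*, that is, of finite index in the integral unitary group. McMullen [Mc] posed this question for $k_1=\dots=k_n=1$, the Burau case.

### What was known

Suppose that $d\nmid\sum k_j$.

* **Definite forms.** The group $\Gamma$ is finite if and only if every $s\in(\mathbb Z/d)^\times$ satisfies
$$\sum_j\Big\{\frac{k_js}{d}\Big\}<1\quad\text{or}\quad\sum_j\Big\{\frac{-k_js}{d}\Big\}<1.\tag{1}$$
See Ghate–Venkataramana [GV], who recover from this the lists of Schwarz and Cohen–Wolfart.
* **Real rank one.** Deligne and Mostow [DM, Mo1, Mo2] determined when $\Gamma$ is discrete in $\mathrm U(n-2,1)$. It is then a lattice.
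* **Higher rank.** Venkataramana [V1, V2] proved arithmeticity when $n>2d$ and the $k_j$ are prime to $d$. Menet and Nguyen [MN] proved it when a proper subsum of the $k_j$ is divisible by $d$, under some further hypotheses. In the Burau case with $d\ne3,4,6$, their theorem covers all $n>d$.

These higher rank results depend on unipotent elements. In the Burau case with $n\le d$ the form is anisotropic, so there are none. To my knowledge, no group $\Gamma$ in the whole family was known to be a cocompact arithmetic group of higher rank.

The same obstacle arises in a problem posed by Nori in 1983 (see [CV]): for which $H<G$ must a Zariski dense discrete subgroup of $G$ that contains a lattice of $H$ be a lattice in $G$? In higher rank the answer is positive for horospherical $H$ [BM]. Chatterji and Venkataramana [CV] gave positive answers for groups containing $\mathrm{SL}_3(\mathbb Z)$ or $\mathrm{Sp}_4(\mathbb Z)$ as a corner block. They also proved superrigidity for large $H$, but their proofs of finite covolume use unipotents. The answer is negative when $G$ has rank one [CV], and for many higher rank pairs [DGK].

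### Results

**Theorem A.** *Let $V$ be a real quadratic or complex Hermitian space of signature $(p,q)$ with $p,q\ge2$. In the real case assume $p+q\ge5$. Let $W$ be a nondegenerate hyperplane, and let $H=\mathrm{SO}_0(W)$ or $\mathrm{SU}(W)$ respectively. A discrete group of isometries of $V$ containing a lattice of $H$ either preserves $W$ or is a lattice in the isometry group of $V$.*

The lattice of $H$ may be cocompact, and $H$ may have rank one. Over number fields we can allow any codimension. The *real rank* of a form of signature $(p,q)$ is $\min(p,q)$.

**Theorem B.** *Let $V$ be an anisotropic Hermitian space over a CM field, and let $\Gamma\subset\mathrm U(V)$ preserve an integral lattice. Assume either that $\Gamma$ is irreducible and generated by complex reflections, or that all its finite index subgroups are irreducible. Suppose that $\Gamma$ contains an arithmetic subgroup of $\mathrm{SU}(U)$, for a subspace $U$ of real rank at least two at some place. Then $\Gamma$ is arithmetic.*

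The next theorem extends the finiteness criterion of [GV], and Mostow's theorem, to all remaining signatures.

**Theorem C.** *Suppose that $d\nmid\sum k_j$ and that the monodromy group $\Gamma$ lies in $\mathrm U(p,q)$ with $p,q\ge2$. The following are equivalent:*

*(a) $\Gamma$ is discrete in $\mathrm U(p,q)$;*

*(b) $\Gamma$ is a lattice in $\mathrm U(p,q)$;*

*(c) condition (1) holds for every $s\in(\mathbb Z/d)^\times$ other than $\pm1$.*

*When they hold, $\Gamma$ is arithmetic.*

Write $\Gamma_n(d)$ for the monodromy group of the full braid group $B_n$ in the Burau case.

**Theorem D.**

*(i) For $d=8,9,10,12$, the group $\Gamma_n(d)$ is arithmetic for every $n\ge3$. For $d=14$ it is arithmetic for every $n\ge 3$ except possibly $n=5$.*

*(ii) Let $d=d_0e_1\cdots e_l$, where $d_0\in\{8,10,12,14\}$, $e_1=2$, and $2\le e_i\le e_1\cdots e_{i-1}$ for $i\ge2$. Then $\Gamma_n(d)$ is arithmetic for every $n\ge7d/d_0$.*

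For example, we obtain arithmeticity for $d=7\cdot2^k$ $(k\ge1)$ and $n\ge d/2$. For any $m$ and all large $k$, we obtain it for $d=2^km$ and $n\ge7d/8$. The groups with $n\le d$ are cocompact, and their real ranks and the degrees of their fields are unbounded. We do not settle McMullen's question for all $(n,d)$. In particular, we obtain nothing new in the Burau case for primes $d\ge7$.

### Method

Property (T) bounds the growth of discrete subgroups of infinite covolume, an idea of Corlette [Co] developed in higher rank by Quint [Qu]. Frączyk and Oh [FO] observed that lattices of $\mathrm{SO}(n,1)$ attain this bound in $\mathrm{SO}(n,2)$. We show that a lattice of $H$ always attains the bound along one wall of the Weyl chamber, and that any element moving $W$ increases the growth strictly. The second step adapts the growth gap argument of Dal'bo, Otal and Peigné [DOP]. Theorem D(ii) needs a further device, Lemma 4, which passes from a field to a larger one.

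We use the following standard results [Ma, PR]: the Borel density theorem, Moore's ergodicity theorem, the Borel–Harish-Chandra theorem, strong approximation, and Margulis' superrigidity and normal subgroup theorems.

## 2. Decay of spherical matrix coefficients

Let $V=\mathbb F^n$ and $W=v^\perp$ be as in Theorem A, with form $\langle\,,\rangle$. Put
$$\kappa=\dim_{\mathbb R}\mathbb F,\qquad Q=\kappa(n-1)-2,$$
and let $G=\mathrm{SO}_0(V)$ or $\mathrm{SU}(V)$. The subgroup $H$ fixes $v$.

Choose an orthogonal basis of vectors of norm $\pm1$ containing a multiple of $v$. Let $\|\cdot\|$ denote the associated Euclidean and operator norms, and let $K$ be the associated maximal compact subgroup.

In the Cartan decomposition $g=k\,a(t)\,k'$, the singular values of $g$ are $e^{\pm t_1},\dots,e^{\pm t_r},1,\dots,1$, with $\|g\|=e^{t_1}$. Let $s_2(g)$ be the second largest, so that $\|\wedge^2g\|=\|g\|s_2(g)$. The Haar density in these coordinates is $\prod_{\alpha>0}(\sinh\alpha(t))^{m_\alpha}$. The coefficient of $t_1$ in $\sum m_\alpha\alpha$ is $Q+\kappa$ for $G$ and $Q$ for $H$.

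**Lemma 1.** *Let $\pi$ be a unitary representation of $G$ without nonzero invariant vectors. For $K$-fixed unit vectors $f,f'$ and $\varepsilon>0$,*
$$|\langle\pi(g)f,f'\rangle|\le C_\varepsilon\|g\|^{-\kappa+\varepsilon}.$$

*Proof.* In the real case, Oh's theorem [Oh, Theorem 1.1] bounds the left side by $C_\varepsilon\prod_{\alpha\in S}e^{-(1-\varepsilon)\alpha(t)/2}$, for any strongly orthogonal set $S$ of positive roots. Take $S=\{t_1-t_2,\ t_1+t_2\}$.

In the complex case we need twice this exponent. The element $a(0,0,t_3,\dots,t_r)$ commutes with the copy of $\mathrm{SU}(2,2)$ containing $a(t_1,t_2,0,\dots,0)$. By Moore's theorem that subgroup has no invariant vectors. So we may assume $G=\mathrm{SU}(2,2)$. By direct integral decomposition, we may also assume that $\pi$ is irreducible and nontrivial. The unitary dual of this group is known [KS], but we give a direct argument, using positive operators in the manner of Shimura [Sh].

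Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Here $\mathfrak p$ is the space of complex $2\times2$ matrices $Z$, the subspace $\mathfrak a$ consists of the real diagonal ones, and $\rho=(3,1)$. An irreducible representation with a $K$-fixed vector $\xi$ has a parameter $\nu=(\nu_1,\nu_2)$. In finite dimension, $\nu$ is the highest weight plus $\rho$. Each $D\in U(\mathfrak g)^K$ acts on $\xi$ by a scalar $\chi_D(\nu)$, which is a symmetric polynomial in $\nu_1^2,\nu_2^2$. Its degree in $\nu$ is at most $\deg D$, and its part of that degree is the restriction to $\mathfrak a$ of the symbol of $D$ [He, II.5].

Let $\tau$ be a $K$-stable space of homogeneous polynomials on $\mathfrak p$, embedded in $U(\mathfrak g)$ by the Killing form and symmetrization. Put $D_\tau=\sum u_j^*u_j$, for an orthonormal basis $(u_j)$ of $\tau$. In a unitary representation $\chi_{D_\tau}(\nu)\ge0$. In a representation sharing no $K$-type with $\tau$, we have $\chi_{D_\tau}(\nu)=0$. We use three such spaces:

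* $\tau_0$, the complex-valued real-linear forms;
* $\tau_1=\mathbb C\det Z$;
* $\tau_2$, spanned by the entries of the traceless part of $ZZ^*$.

The leading parts of the three polynomials are positive multiples of $-(\nu_1^2+\nu_2^2)$, $\nu_1^2\nu_2^2$ and $(\nu_1^2-\nu_2^2)^2$. All three vanish at $(3,1)$, the parameter of the trivial representation.

The adjoint representation is spherical, with $\nu=(5,1)$. It does not contain $\tau_1$, as the action of the centre of $K$ shows. The traceless symmetric square of $\wedge^2\mathbb C^4$ is spherical, with $\nu=(5,3)$. Its $\mathrm{SU}(2)\times\mathrm{SU}(2)$-types are $3\otimes3$, $2\otimes2$ and $1\otimes1$, whereas $\tau_2=3\otimes1$.

These zeros determine the three polynomials up to positive factors. For our $\pi$ we obtain
$$10-\nu_1^2-\nu_2^2>0,\tag{2}$$
$$(\nu_1^2-1)(\nu_2^2-1)\ge0,\tag{3}$$
$$\big((\nu_1+\nu_2)^2-4\big)\big((\nu_1-\nu_2)^2-4\big)\ge0.\tag{4}$$
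Inequality (2) is strict because $\mathfrak p\xi\ne0$.

Normalize $\operatorname{Re}\nu_1\ge\operatorname{Re}\nu_2\ge0$, and suppose that $\operatorname{Re}\nu_1>1$. By (2) and (3), the numbers $\nu_1^2,\nu_2^2$ have real sum and real product. If they are not real, then $\nu_2=\bar\nu_1$, which contradicts (4). If they are real, then $\nu_1>1$. Now (3) gives $\nu_2\ge1$, and (4) gives $\nu_1\ge\nu_2+2$. This contradicts (2).

Thus $\operatorname{Re}\nu_1,\operatorname{Re}\nu_2\le1$. The standard estimates for spherical functions [Kn, Proposition 7.15] give
$$|\varphi_\nu(a(t))|\le e^{t_1+t_2}\varphi_0(a(t))\le C(1+t_1)^Ce^{-2t_1}.\qquad\square$$

## 3. The growth argument

To handle several archimedean places, we allow an auxiliary factor. Let $M$ be a connected semisimple linear Lie group, possibly trivial, and put $|m|=\max(\|m\|,\|m^{-1}\|)$. An element $\gamma=(g,m)$ of $G\times M$ acts on $V$ through $g$. We write $\|\gamma\|=\|g\|$, $s_2(\gamma)=s_2(g)$ and $|\gamma|=|m|$.

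**Proposition 2.** *Let $\Gamma\subset G\times M$ be discrete. Suppose that $\Gamma$ contains a lattice $\Delta$ of $H\times M'$, for a closed subgroup $M'\subset M$, and that $\Gamma$ does not preserve $W$. Then $L^2(\Gamma\backslash(G\times M))$ has a nonzero $G$-invariant vector.*

*Proof.* Suppose not. We will use the following identity twice. Let $\Lambda$ be discrete in a unimodular group $L$, and let $\Omega$ be a compact neighbourhood of $1$. Put $f(\Lambda x)=\sum_\lambda1_\Omega(\lambda x)$, and let $\Phi(y)=\langle\pi(y)f,f\rangle\ge0$ be its matrix coefficient in $L^2(\Lambda\backslash L)$. For measurable $\psi\ge0$, unfolding gives
$$\int_L\Phi\,\psi=\sum_{\lambda\in\Lambda}\int_\Omega\int_\Omega\psi(x^{-1}\lambda z)\,dx\,dz.\tag{5}$$

**Step 1: an upper bound for $\Gamma$.** Apply (5) to $\Gamma\subset G\times M$, with $\Omega=\Omega K$ and
$$\psi_\varepsilon(\gamma)=\|\gamma\|^{-Q-\varepsilon}\big(s_2(\gamma)|\gamma|\big)^{-A}.$$
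The Haar density of $G$ is at most $\|g\|^{Q+\kappa}s_2(g)^{A_0}$ for some $A_0$. Fix $A\ge A_0$ with $\int_M|m|^{-A}dm<\infty$. Lemma 1 gives $\Phi(g,m)\ll\|g\|^{-\kappa+\varepsilon/2}$, so the left side of (5) is finite. Translation on either side by elements of a compact set changes $\psi_\varepsilon$ by a bounded factor. Hence
$$\sum_{\gamma\in\Gamma}\psi_\varepsilon(\gamma)<\infty\quad\text{for every }\varepsilon>0.\tag{6}$$

**Step 2: divergence for $\Delta$.** Apply (5) to $\Delta\subset H\times M'$, with $\Omega=\Omega(K\cap H)$. Take $\psi(h,m)=\|h\|^{-Q}$ if $s_2(h)\le2$ and $|m|\le2$, and $\psi=0$ otherwise.

Write the Cartan component of $h$ as $a_tb$, where $a_t=a(t,0,\dots)$ and $b=a(0,t_2,\dots)$. If $H$ has rank one, then $b=1$. By the mean ergodic theorem,
$$\frac1T\int_0^T\Phi(a_tb,m)\,dt\longrightarrow\langle\pi(b,m)Pf,f\rangle,$$
where $P$ is the projection onto the vectors fixed by all $a_t$. The constants lie in $L^2$, so $Pf\ne0$. The limit is therefore positive for $(b,m)$ near $1$.

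For each $b$ off the walls, the Haar density of $H$ is at least $c(b)e^{Qt}$ for large $t$, with $c(b)>0$. So the left side of (5) is infinite. Hence, for some $C_0$,
$$\sum_{\delta\in D}\|\delta\|^{-Q}=\infty,\qquad D=\{\delta\in\Delta:\ s_2(\delta)\le C_0,\ |\delta|\le C_0\}.$$
Call a subset of $D$ *large* if this sum diverges over it.

**Step 3: an invariant cone.** By compactness there is $R\in\operatorname{End}V$ of norm one such that $\{\delta\in D:\delta/\|\delta\|\in\mathcal N\}$ is large for every neighbourhood $\mathcal N$ of $R$. By discreteness, $R=\lim\delta_i/\|\delta_i\|$ with $\|\delta_i\|\to\infty$.

The $\delta_i$ are isometries fixing $v$, and $s_2(\delta_i)$ is bounded. So $R$ has rank one, $Rv=0$, and $\langle Rx,v\rangle=\langle Rx,Rx\rangle=0$ for all $x$. Thus
$$Rx=\langle x,\eta\rangle\xi,\qquad \xi,\eta\in W\smallsetminus\{0\},\quad\langle\xi,\xi\rangle=0.$$

By Borel density, $\Delta$ is irreducible on $W$, so each of $\Delta\xi$ and $\Delta\eta$ spans $W$. Choose $\gamma_0\in\Gamma$ with $\gamma_0W\ne W$, and then $\delta_1\in\Delta$ with $\gamma_0\delta_1\xi\notin W$. This vector is isotropic, so it does not lie in $W^\perp=\mathbb Fv$. Hence some $\delta_2\in\Delta$ satisfies $\langle\delta_2\gamma_0\delta_1\xi,\eta\rangle\ne0$.

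Put $\gamma=\delta_2\gamma_0\delta_1$, and let $x_0$ be the multiple of $\gamma\xi$ with $\langle x_0,v\rangle=1$. Then $Rx_0\ne0$. In the affine hyperplane $\langle x,v\rangle=1$, choose a closed ball $B$ about $x_0$ on which $R$ does not vanish. Put $\mathcal C=\mathbb F^\times B$.

The compact set $\gamma RB\subset\mathbb F^\times x_0$ lies in the interior of $\mathcal C$. Taking $\mathcal N$ small, we obtain a large set $D'$ and $c>0$ such that
$$\gamma\delta\,\mathcal C\subset\mathcal C,\qquad\|\delta x\|\ge c\|\delta\|\|x\|\qquad(\delta\in D',\ x\in\mathcal C).\tag{7}$$

**Step 4: the sets $\delta\mathcal C$ have bounded overlap.** Suppose that $\delta\mathcal C$ meets $\delta'\mathcal C$, with $\delta,\delta'\in D'$. Then $\delta x$ is proportional to $\delta'x'$ for some $x,x'\in B$. Pairing with $v$ shows that these two vectors are equal. Call their common value $y$.

For a unit vector $z$, write $\delta z=\lambda y+u$, with $u$ orthogonal to $y$ in the Euclidean sense. By (7),
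$$|\lambda|\le\frac{\|\delta\|}{\|y\|}=O(1),\qquad\|u\|=\frac{\|\delta z\wedge\delta x\|}{\|y\|}\le\frac{C_0}c.$$
Also $\langle y,y\rangle=\langle x,x\rangle=O(1)$ and $\langle u,y\rangle=\langle z,x\rangle-\lambda\langle x,x\rangle=O(1)$.

The same bounds hold for $\delta'z'=\lambda'y+u'$, for any unit vector $z'$. Expanding gives $\langle\delta z,\delta'z'\rangle=O(1)$, uniformly. So $\delta^{-1}\delta'$ is bounded in $G$. It is also bounded in $M$, and therefore lies in a fixed finite set.

Thus the intersection graph of the sets $\delta\mathcal C$, $\delta\in D'$, has bounded degree. Colour it with finitely many colours. Some colour class $D''$ is large, and the sets $\gamma\delta\mathcal C\subset\mathcal C$, $\delta\in D''$, are pairwise disjoint.

**Step 5: too many words.** For fixed $k$, the products $w=\gamma\delta_1\cdots\gamma\delta_k$ with $\delta_i\in D''$ are distinct. Indeed $w\mathcal C$ determines $\delta_1$, and we cancel and repeat. Put $\Pi=\prod\|\delta_i\|$. By (7) and submultiplicativity, there is a constant $C_1$ with
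$$C_1^{-k}\Pi\le\|w\|\le C_1^k\Pi,\qquad\|\wedge^2w\|\le C_1^k\Pi,\qquad|w|\le C_1^k.$$
In particular $s_2(w)\le C_1^{2k}$. So there is $C_2$, independent of $k$ and of $\varepsilon\in(0,1)$, with
$$\sum_{w\in\Gamma}\psi_\varepsilon(w)\ge\Big(C_2^{-1}\sum_{\delta\in D''}\|\delta\|^{-Q-\varepsilon}\Big)^k.$$
Since $D''$ is large, the bracket exceeds $1$ for small $\varepsilon$. Letting $k\to\infty$ contradicts (6). $\square$

**Proof of Theorem A.** Let $\Gamma$ be the discrete group and $\Delta\subset\Gamma$ the lattice of $H$. Suppose that $\gamma W\ne W$ for some $\gamma\in\Gamma$. The only hyperplane preserved by $\gamma\Delta\gamma^{-1}$ is $\gamma W$, so $\Gamma\cap G$ does not preserve $W$. Apply Proposition 2 with $M$ trivial. A nonzero constant function is then square integrable on $(\Gamma\cap G)\backslash G$. Since $G$ is cocompact in the isometry group, $\Gamma$ is a lattice. $\square$

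## 4. Hermitian spaces over CM fields

Let $E$ be a CM field and $V$ a nondegenerate Hermitian space over $E$. We also allow skew-Hermitian forms, which become Hermitian after scaling. Each archimedean place $\tau$ gives a complex space $V_\tau$.

Call $\Gamma\subset\mathrm U(V)$ *integral* if it preserves an $\mathcal O_E$-lattice. Its determinants are then roots of unity in $E$, so $\Gamma\cap\mathrm{SU}(V)$ has finite index in $\Gamma$. A *root* of a complex reflection $r$ is a vector spanning the image of $r-1$.

For a nondegenerate subspace $U$, let $\mathrm{SU}(U)$ act trivially on $U^\perp$. Call $U$ *full* if $\Gamma$ contains an arithmetic subgroup of $\mathrm{SU}(U)$. Nondegenerate subspaces and $\Gamma$-translates of full subspaces are full. An integral group is arithmetic exactly when $V$ is full.

**Proposition 3.** *Let $\Gamma$ be integral, and suppose that $V_\tau$ has real rank at least two for some $\tau$. If $W$ is a full hyperplane not preserved by $\Gamma$, then $\Gamma$ is arithmetic.*

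*Proof.* Put $G=\mathrm{SU}(V_\tau)$, $M=\prod_{\tau'\ne\tau}\mathrm{SU}(V_{\tau'})$ and $M'=\prod_{\tau'\ne\tau}\mathrm{SU}(W_{\tau'})$. The group $\Gamma_1=\Gamma\cap\mathrm{SU}(V)$ is discrete in $G\times M$. It contains arithmetic subgroups of $\mathrm{SU}(W)$ and of $\mathrm{SU}(W')$, for a translate $W'\ne W$. In particular it does not preserve $W$.

Proposition 2 gives a nonzero $G$-invariant function $f\in L^2(\Gamma_1\backslash(G\times M))$. We may regard $f$ as a function on $M$. It is left invariant under the closure $N$ of the projection of $\Gamma_1$ to $M$.

Both $W_\tau$ and $W'_\tau$ are indefinite. By strong approximation, $N$ contains $\mathrm{SU}(W_{\tau'})$ and $\mathrm{SU}(W'_{\tau'})$ for each $\tau'\ne\tau$. As a real $\mathfrak{su}(W_{\tau'})$-module,
$$\mathfrak{su}(V_{\tau'})=\mathfrak{su}(W_{\tau'})\oplus\mathbb R\oplus W_{\tau'},$$
and the three summands are irreducible and pairwise non-isomorphic. The algebra generated by $\mathfrak{su}(W_{\tau'})$ and $\mathfrak{su}(W'_{\tau'})$ does not preserve $W_{\tau'}$. It therefore contains the third summand, which generates $\mathfrak{su}(V_{\tau'})$.

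Hence $N=M$, and $f$ is constant. So $\Gamma_1$ is a lattice contained in an arithmetic lattice, and has finite index in it. $\square$

**Proof of Theorem B.** All subspaces of $V$ are nondegenerate. Let $\tau$ be the given place, and let $W\supset U$ be a full subspace of maximal dimension.

*Claim: if $\gamma\in\Gamma$ and $\gamma W\cap W\ne0$, then $\gamma W=W$.*

Suppose otherwise, and take $0\ne y\in\gamma W\cap W$. Since $\gamma W$ is dense in the indefinite space $\gamma W_\tau$, there is $x\in\gamma W\smallsetminus W$ whose norm at $\tau$ has sign opposite to that of $y$. The plane $P=Ex+Ey$ is full and indefinite at $\tau$. So $\Gamma\cap\mathrm{SU}(P)$ is irreducible on $P$, by Borel density, and does not preserve the line $P\cap W$. Hence $\Gamma\cap\mathrm{SU}(W+Ex)$ does not preserve $W$. By Proposition 3, $W+Ex$ is full. This contradicts maximality and proves the claim.

A reflection fixes a nonzero vector of $W$, so every reflection in $\Gamma$ preserves $W$. Under the first hypothesis of the theorem, this gives $W=V$.

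Under the second hypothesis, let $W'$ be a translate of $W$, and let $P\subset W'$ be any plane indefinite at $\tau$. The group $\Gamma\cap\mathrm{SU}(P)$ fixes $W\cap P^\perp\ne0$ pointwise, so it preserves $W$. By Borel density, $\mathrm{SU}(P_\tau)$ preserves $W_\tau$. These groups generate a dense subgroup of $\mathrm{SU}(W'_\tau)$. Hence $W'=W$ or $W'\perp W$. So $W$ has finitely many translates, a finite index subgroup preserves it, and $W=V$. $\square$

We now explain how to enlarge the field. Let $E_0\subset E$ be a CM subfield with $E/E_0$ Galois. Let $V$ be anisotropic, and let $W_0\subset V$ be an $E_0$-subspace on which the form takes values in $E_0$. Its $E$-span is $W=W_0\otimes_{E_0}E$. The group $\operatorname{Gal}(E/E_0)$ acts semilinearly on $W$, compatibly with the form.

**Lemma 4.** *Let $\Gamma$ be integral. Suppose that it contains an arithmetic subgroup of $\mathrm{SU}(W_0)$, acting trivially on $W^\perp$, and a reflection $r$ with root $w$. Let $X\subset W$ be an $E$-subspace such that:*

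1. *$\sigma X$ is orthogonal to $X$ and to $w$, for every $\sigma\ne1$ in $\operatorname{Gal}(E/E_0)$;*
2. *$w\notin X$ and $w\notin X^\perp$;*
3. *$X'=X+Ew$ has real rank at least two at some place.*

*Then $X'$ is full.*

*Proof.* The spaces $\sigma X$ are mutually orthogonal. For $g\in\mathrm{SU}(X)$, the isometry $\tilde g=\prod_\sigma\sigma g\sigma^{-1}$ of $W$ commutes with the Galois action, so it lies in $\mathrm{SU}(W_0)$. The map $g\mapsto\tilde g$ is a homomorphism of algebraic groups over $\mathbb Q$. It therefore sends some arithmetic subgroup $\Delta\subset\mathrm{SU}(X)$ into $\Gamma$.

By condition 1, $\tilde g$ and $g$ agree on $X'$. So $\Gamma'=\langle\Delta,r\rangle$ is an integral subgroup of $\mathrm U(X')$. By condition 2 it does not preserve $X$. By Proposition 3 it is arithmetic.

Let $N$ be the normal subgroup of $\Gamma'$ generated by the reflections $grg^{-1}$, $g\in\Delta$. Since $gw=\tilde gw$, we have $grg^{-1}=\tilde gr\tilde g^{-1}$ on all of $V$. Thus $N\subset\Gamma$, and $N$ acts trivially on $X'^\perp$.

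The vectors $gw$ have the same nonzero component in $X^\perp$. By Borel density they have infinitely many different components in $X$. So $N$ contains infinitely many reflections. By Margulis' normal subgroup theorem, $N$ has finite index in $\Gamma'$. $\square$

## 5. The Gassner representation

We use the affine form of Fox calculus, as in [CM]. Let $x_j=e^{2\pi i\mu_j}$, with $0<\mu_j<1$ rational, and put $E=\mathbb Q(x_1,\dots,x_n)$. On the space with basis $p_1,\dots,p_n$, define a skew-Hermitian form, linear in the first variable, by
$$[p_j,p_j]=\frac{1+x_j}{1-x_j}=i\cot\pi\mu_j,\qquad[p_j,p_k]=1\quad(j<k).\tag{8}$$
Put $V_x=\{\sum a_jp_j:\sum a_j=0\}$ and $h=-i[\,,]$.

Let $g_j$ be the homothety of the affine space $\sum a_j=1$ with centre $p_j$ and ratio $x_j$. The $j$th braid generator replaces $(g_j,g_{j+1})$ by $(g_jg_{j+1}g_j^{-1},g_j)$. It exchanges the two ratios and replaces the centres by
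$$\big((1-x_j)p_j+x_jp_{j+1},\ p_j\big).$$
Direct substitution shows that the new centres satisfy (8) for the new order of the ratios. The $\mathcal O_E$-span of the vectors $(1-x_j)p_j$ is unchanged.

A braid that restores the sequence of ratios thus gives an isometry, sending the old centres to the new ones. These isometries form an integral group $\Gamma_x\subset\mathrm U(V_x)$, in which the image of the pure braid group has finite index. Reordering the $x_j$ gives a conjugate group.

For $\mu_j=k_j/d$ with $\sum\mu_j\notin\mathbb Z$, this is the monodromy representation of Section 1. It is absolutely irreducible, and $h$ has signature
$$(n-1-q,\ q),\qquad q=\Big\lfloor\sum\mu_j\Big\rfloor.\tag{9}$$
If $\sum\mu_j\in\mathbb Z$, the form has a one-dimensional radical, and the monodromy is the action on the quotient. See [DM, §2], [V2] and [MN] for these facts.

For an interval $I$ of indices, put $g_I=\prod_{j\in I}g_j$ and $x_I=\prod_{j\in I}x_j$. Let $V_I$ be the span of the differences $p_j-p_k$ with $j,k\in I$. We need three observations.

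**Twists.** The full twist on $I$ applies $g_I$ to the $p_j$ with $j\in I$ and fixes the others. Its trace on $V_x$ is
$$(|I|-1)x_I+n-|I|.\tag{10}$$
If $x_I\ne1$, the braids supported on $I$ act trivially on $V_I^\perp$.

**Cables.** Partition the indices into consecutive intervals $I_k$ with $y_k=x_{I_k}\ne1$, and let $P_k$ be the centre of $g_{I_k}$. For $I_k=\{a,\dots,b\}$,
$$(1-y_k)P_k=\sum_{j=a}^bx_a\cdots x_{j-1}(1-x_j)p_j.$$
A telescoping sum gives $[P_k,p_j]=(1+y_k)/(1-y_k)$ for all $j\in I_k$. So the $P_k$ satisfy (8) for the tuple $y$, and there is an orthogonal decomposition
$$V_x=(V_y\otimes E)\oplus\bigoplus_kV_{I_k}.$$
The projection to the first summand replaces each $p_j$, $j\in I_k$, by $P_k$.

A pure braid of the cables $I_k$ acts on $V_y$ by the representation attached to $y$. It conjugates all the $g_j$ in one cable by the same element, so it acts on $V_{I_k}$ by a root of unity in $E$. Therefore *$\Gamma_x$ contains a finite index subgroup of $\Gamma_y$, acting trivially on $V_y^\perp$.*

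**Roots.** Suppose that all $x_j$ equal $\zeta\ne-1$. The braid generators then act as reflections with roots $p_{j+1}-p_j$. For any indices $a<j_1<\dots<j_l<b$, the vector
$$g_{j_1}\cdots g_{j_l}(p_b)-p_a=-p_a+(1-\zeta)\sum_{k=1}^l\zeta^{k-1}p_{j_k}+\zeta^lp_b\tag{11}$$
is the root of a reflection in $\Gamma_x$. To see this, move $g_b$ leftwards to position $a+1$, using the braid move to pass each $g_{j_k}$ and its inverse to pass the others. The resulting element of $\Gamma_x$ sends $p_{a+1}-p_a$ to (11).

## 6. Proof of Theorem C

By (9), condition (1) for $s$ says that the Galois conjugate $V_{x^s}$ is definite. Under (c), the integral unitary group is thus a lattice in $\mathrm U(p,q)$. This proves (c)⇒(a). It also shows that (b) and (c) together imply arithmeticity.

**(a)⇒(b).** We prove, by induction on $n$, that a discrete group $\Gamma_x$ is a lattice whenever $\prod x_j\ne1$, the $x_j$ are not all $-1$, and $V_x$ is indefinite of dimension at least three. In real rank one this is Mostow's theorem ([Mo2]; see also [YZ, §2.3]).

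In higher rank we have $n\ge5$. We may assume $x_1\ne-1$. If two of $x_2,\dots,x_n$ have product different from $1$, choose such a pair. Otherwise $x_2=\dots=x_n=-1$, and we choose $x_1,x_2$. Reorder so that the chosen pair is adjacent, and make it a cable.

The resulting tuple $y$ has no entry $1$, and some entry different from $-1$. The space $V_y$ spans a nondegenerate indefinite hyperplane. The group $\Gamma_y$ is discrete, since a finite index subgroup of it lies in $\Gamma_x$. By induction it is a lattice. As $\Gamma_x$ is irreducible, Theorem A shows that $\Gamma_x$ is a lattice.

**(b)⇒(c).** Let $\varrho_s$ be the representation of the pure braid group on $V_{x^s}$, and suppose that $V_{x^s}$ is indefinite. By Borel density, the projective image of $\varrho_1$ is Zariski dense in $\mathrm{PGL}_{n-1}(\mathbb C)$. The same then holds for its Galois conjugate $\varrho_s$.

By superrigidity, the isomorphism between these projective images extends to an algebraic automorphism of $\mathrm{PGL}_{n-1}$. Such an automorphism is inner up to duality, and the dual of $\varrho_s$ is $\varrho_{-s}$. After replacing $s$ by $-s$ if necessary, we get $\varrho_s\cong\chi\otimes\varrho_1$ for a character $\chi$.

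Each standard pure braid generator has eigenvalue $1$ with multiplicity at least $n-2$ in both representations. Since $2(n-2)>n-1$, we have $\chi=1$. By (10), $x_I^s=x_I$ for all intervals $I$ of length two or three. Taking quotients gives $x_j^s=x_j$ for all $j$, so $s\equiv1\pmod d$. $\square$

## 7. Proof of Theorem D

Let $\zeta$ be a primitive $d$th root of unity, and write $V_n=V_{(\zeta,\dots,\zeta)}$. The places of $\mathbb Q(\zeta)$ correspond to the embeddings $\zeta\mapsto e^{2\pi i\theta}$, where $\theta\in(0,\frac12)$ has exact denominator $d$. For $n<d$, the space $V_n$ is definite at $\theta=1/d$, and hence anisotropic.

Call $(n,d)$ *good* if $n<d$ and $V_n$ has a full subspace of real rank at least two at some place. In that case $(n',d)$ is good for all $n\le n'<d$, and Theorem B shows that these groups $\Gamma_{n'}(d)$ are arithmetic.

The space $V_{d-1}$ maps isometrically, and $B_{d-1}$-equivariantly, onto $V_d$ modulo its radical. So $\Gamma_d(d)$ is arithmetic too. The cases $n'>d$ are covered by [MN]. Thus a good pair $(n,d)$ gives arithmeticity for all $n'\ge n$.

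### Step 1: initial cases

We use Mostow's criterion [Mo1]. Take weights $\mu_j\in(0,1)$, including the weight at infinity, with sum $2$, and fix a set of indices having equal weights. Suppose that, whenever $\mu_j+\mu_k<1$ with $j\ne k$, the number $(1-\mu_j-\mu_k)^{-1}$ lies in $\mathbb Z$, or in $\frac12\mathbb Z$ if both indices belong to the fixed set. Then the monodromy group is a lattice.

Consider the following values.

| $d$ | 8 | 9 | 10 | 12 | 14 |
|---|---|---|---|---|---|
| $\theta$ | 3/8 | 4/9 | 3/10 | 5/12 | 5/14 |
| $c$ | 2 | 1 | 3 | 1 | 2 |
| $4\theta+\{c\theta\}$ | 18/8 | 20/9 | 21/10 | 25/12 | 30/14 |

Let $3\le n<4+c$ and $(n,d)\ne(5,14)$. By (9), $V_n$ is definite at every place other than $\theta$. At $\theta$, either it is definite, or the weights $(\theta,\dots,\theta,2-n\theta)$ satisfy Mostow's criterion. So $\Gamma_n(d)$ is arithmetic. In particular this holds for $n=4$.

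Now let $y=(\zeta,\zeta,\zeta,\zeta,\zeta^c)$. By the last row of the table, $V_y$ has signature $(2,2)$ at $\theta$. Its hyperplane $V_4$ is full, so $\Gamma_y$ is arithmetic by Proposition 3. By cabling, $(4+c,d)$ is good. This proves (i), and shows that $(7,d_0)$ is good for $d_0=8,10,12,14$.

### Step 2: the pair $(14,2d_0)$ is good for these $d_0$

Let $d=2d_0$, $E=\mathbb Q(\zeta)$ and $E_0=\mathbb Q(\zeta^2)$. The nontrivial automorphism of $E/E_0$ is $\sigma:\zeta\mapsto-\zeta$. Group $14$ strands into seven cables of two. Let $W_0$ be the $E_0$-span of the differences of $P_1,\dots,P_7$. Since $\Gamma_7(d_0)$ is arithmetic, $\Gamma_{14}(d)$ contains an arithmetic subgroup of $\mathrm{SU}(W_0)$.

Put $b_j=\zeta^j(P_{j+1}-P_j)$ for $1\le j\le6$. By (8), the Gram matrix of $h$ in this basis, at the place $\theta$, is $T/\sin2\pi\theta$. Here $T$ is tridiagonal, with diagonal entries $2\cos2\pi\theta$ and adjacent entries $-1$. In particular $b_j\mapsto b_{7-j}$ is an isometry.

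Let $X$ be the span of the vectors $b_j+b_{7-j}$. As $\sigma b_j=(-1)^jb_j$, the space $\sigma X$ is spanned by the vectors $b_j-b_{7-j}$. So $\sigma X\perp X$.

In (11), take $l=1$, with $a,j_1,b$ in cables $3,4,5$. The resulting root $w$ projects to
$$u=-P_3+(1-\zeta)P_4+\zeta P_5=\zeta^{-3}(b_3+b_4)\in X.$$
Also $w\ne u$, since $w$ involves only one strand of cable $3$. So conditions 1 and 2 of Lemma 4 hold.

For $d=16,20,24,28$, choose $\theta=\frac5{16},\frac7{20},\frac7{24},\frac9{28}$ respectively. In each case $3<14\theta<5$. The eigenvalues of $T$ on symmetric vectors are $2\cos2\pi\theta-2\cos(k\pi/7)$ for $k=1,3,5$. So $X$ has signature $(1,2)$.

The vector $w-u$ lies in the orthogonal sum of the lines $V_{I_k}$, each spanned by a vector of norm $2\cot\pi\theta>0$. Thus $X+Ew$ has signature $(2,2)$. It is full by Lemma 4.

### Step 3: further extensions

*Claim: suppose that $(m,d')$ is good, $4\mid d'$, $d'\ge12$, $e\ge2$ and $m\ge5e+2$. Then $(em,ed')$ is good.*

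Let $\zeta$ have order $ed'$, and put $E=\mathbb Q(\zeta)$ and $E_0=\mathbb Q(\zeta^e)$. Group $em$ strands into cables of $e$, with centres $P_0,\dots,P_{m-1}$. Let $W_0$ be the $E_0$-span of their differences. As before, $\Gamma_{em}(ed')$ contains an arithmetic subgroup of $\mathrm{SU}(W_0)$.

For $y\in E^5$ with $\sum y_k=0$, and for $0\le j<e$, put $y^{(j)}=\sum_{k=1}^5y_kP_{5j+k}$. By (8), this defines $e$ mutually orthogonal isometric copies of the space $Y$ attached to five strands of ratio $\zeta^e$. Set
$$X=\Big\{\sum_{j=0}^{e-1}\zeta^jy^{(j)}\Big\},\qquad\text{so that}\qquad\sigma X=\Big\{\sum_{j=0}^{e-1}\sigma(\zeta)^jy^{(j)}\Big\}.$$
For $\sigma\ne1$ in $\operatorname{Gal}(E/E_0)$, the ratio $\omega=\zeta/\sigma(\zeta)$ is a nontrivial $e$th root of unity. Since $\sum_j\omega^j=0$, we have $X\perp\sigma X$.

In (11), take $a$ in cable $0$ and $b$ in cable $5e+1$, with one intermediate index in each cable $5j+1$, $0\le j<e$. The resulting root $w$ projects to
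$$-P_0+(1-\zeta)\sum_{j=0}^{e-1}\zeta^jP_{5j+1}+\zeta^eP_{5e+1}.$$
By (8),
$$[w,y^{(j)}]=\zeta^j\,\frac{2\zeta^e(1-\zeta)}{1-\zeta^e}\,\bar y_1.$$
The identity $\sum_j\omega^j=0$ now gives $w\perp\sigma X$ for $\sigma\ne1$, while $w\notin X^\perp$. Also $w\notin X$, since $w$ involves cable $0$.

Finally, $X$ is isometric to $Y$ with its form multiplied by $e$. The fraction $\theta'=\frac12-\frac1{d'}$ has exact denominator $d'$ and satisfies $2<5\theta'<3$. By (9), $X$ has signature $(2,2)$ at the places above $\theta'$. Lemma 4 shows that $X+Ew$ is full, which proves the claim.

### Conclusion

By Step 2, the pair $(7e_1,d_0e_1)$ is good. For $i\ge2$ we have $7e_1\cdots e_{i-1}\ge7e_i\ge5e_i+2$. So Step 3 applies successively to $e_2,\dots,e_l$, and $(7d/d_0,\,d)$ is good. This proves (ii). $\square$

## References

[BM] Y. Benoist, S. Miquel, *Arithmeticity of discrete subgroups containing horospherical lattices*, Duke Math. J. 169 (2020).

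[CM] G. Cousin, D. Moussard, *Finite braid group orbits in Aff(C)-character varieties of the punctured sphere*, IMRN (2018).

[Co] K. Corlette, *Hausdorff dimensions of limit sets I*, Invent. Math. 102 (1990).

[CV] I. Chatterji, T. N. Venkataramana, *Discrete linear groups containing arithmetic groups*, arXiv:0905.1813.

[DGK] J. Danciger, F. Guéritaud, F. Kassel, *Combination theorems in convex projective geometry*, preprint (2024).

[DM] P. Deligne, G. D. Mostow, *Monodromy of hypergeometric functions and non-lattice integral monodromy*, Publ. Math. IHÉS 63 (1986).

[DOP] F. Dal'bo, J.-P. Otal, M. Peigné, *Séries de Poincaré des groupes géométriquement finis*, Israel J. Math. 118 (2000).

[FO] M. Frączyk, H. Oh, *Zariski-dense non-tempered subgroups in higher rank of nearly optimal growth*, arXiv:2410.19551.

[GV] E. Ghate, T. N. Venkataramana, *Sums of fractions and finiteness of monodromy*, arXiv preprint (2016).

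[He] S. Helgason, *Groups and Geometric Analysis*, Academic Press, 1984.

[Kn] A. W. Knapp, *Representation Theory of Semisimple Groups*, Princeton, 1986.

[KS] A. W. Knapp, B. Speh, *Irreducible unitary representations of SU(2,2)*, J. Funct. Anal. 45 (1982).

[Ma] G. A. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[Mc] C. T. McMullen, *Braid groups and Hodge theory*, Math. Ann. 355 (2013).

[MN] G. Menet, D.-M. Nguyen, *Representations of braid groups via cyclic covers of the sphere: Zariski closure and arithmeticity*, arXiv:2310.10401.

[Mo1] G. D. Mostow, *Generalized Picard lattices arising from half-integral conditions*, Publ. Math. IHÉS 63 (1986).

[Mo2] G. D. Mostow, *On discontinuous action of monodromy groups on the complex n-ball*, J. Amer. Math. Soc. 1 (1988).

[Oh] H. Oh, *Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants*, Duke Math. J. 113 (2002).

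[PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[Qu] J.-F. Quint, *Propriété de Kazhdan et sous-groupes discrets de covolume infini*, Travaux Math. 14 (2003).

[Sh] G. Shimura, *Invariant differential operators on Hermitian symmetric spaces*, Ann. of Math. 132 (1990).

[V1] T. N. Venkataramana, *Image of the Burau representation at d-th roots of unity*, Ann. of Math. 179 (2014).

[V2] T. N. Venkataramana, *Monodromy of cyclic coverings of the projective line*, Invent. Math. 197 (2014).

[YZ] C. Yu, Z. Zheng, *Commensurability among Deligne–Mostow monodromy groups*, arXiv:2411.09682.
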